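\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\mf}{\mathcal{MF}}
\newcommand{\pmf}{\mathcal{PMF}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mcg}{{\rm Mod}}
\newcommand{\ext}{{\rm Ext}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Harmonic analysis on measured foliations]
{Harmonic analysis of the mapping class group on the space of measured foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mapping class group of a surface preserves the Thurston measure on the
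space $\mf$ of measured foliations, and so acts unitarily on $L^2(\mf)$.
We determine the decomposition of this representation, and of its restriction
to every subgroup of finite index, whenever Teichm\"uller space has complex
dimension at least two.

We show that the commutant is generated by the dilations of $\mf$.
The Mellin transform decomposes $L^2(\mf)$ into a principal series of
representations on the Thurston boundary. We show that all of its members are
irreducible and that no two are equivalent. In particular, the Fourier
transform of the plane, which is the case of the torus, has no equivariant
counterpart on $\mf$.

Both results follow from a rigidity theorem: an intertwiner from one of these
representations to any representation realized on the Thurston boundary
commutes with the functions on the boundary. As an application, we obtain an
analogue of Wiener's theorem on translates.
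\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Thurston measure} $\mu$ is the natural invariant measure for the
action of the mapping class group on the space $\mf$ of measured foliations.
H.~Masur proved in \cite{Mas85} that it is ergodic, and E.~Lindenstrauss and
M.~Mirzakhani classified the locally finite invariant measures in \cite{LM}.
The associated unitary representations were studied by B.~Ma in \cite{Ma1} and
\cite{Ma2}. The subject of this paper is the decomposition of $L^2(\mf,\mu)$
into irreducible representations.

\subsection{Motivation}

\paragraph{{\bf The representation on measured foliations}}
Ma showed in \cite{Ma1} that $L^2(\mf,\mu)$ has no almost invariant vectors.
This representation is reducible, because mapping classes commute with
multiplication of the transverse measure by positive numbers.
For the once-punctured torus there are further symmetries. In that case
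$\mf=(\R^2-\{0\})/\pm1$, the intersection number is the absolute value of the
determinant, and the symplectic Fourier transform is an equivariant operator
whose kernel is a function of the intersection number.
On every surface, $\mf$ has a piecewise linear symplectic structure
(cf.\ \cite{PH}) and an invariant intersection number.
This leads to the following question.

\begin{question}\label{q:1}
Which operators on $L^2(\mf,\mu)$ commute with the mapping class group?
Is there a Fourier transform among them?
\end{question}

\paragraph{{\bf Principal series on the Thurston boundary}}
Diagonalizing the dilations produces a family $(\pi_t)_{t\in\R}$ of unitary
representations on the Thurston boundary $\pmf$. It is the analogue of the
spherical principal series of a Lie group of rank one.
The corresponding irreducibility problem was solved for free groups by
A.~Fig\`a-Talamanca and M.~Picardello \cite{FP}, and for lattices by
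M.~Cowling and T.~Steger \cite{CS}. In both cases $\pi_t$ is equivalent to
$\pi_{-t}$.

The member $\pi_0$ is the quasi-regular representation on the boundary.
It was proved to be irreducible by U.~Bader and R.~Muchnik \cite{BM} for
fundamental groups of closed negatively curved manifolds, by
\L.~Garncarek \cite{Gar} for hyperbolic groups, and by Ma \cite{Ma2} for
mapping class groups of closed surfaces. To our knowledge, the last result is
the only known case of the following question beyond complex dimension one.

\begin{question}\label{q:2}
For which $t$ is the representation $\pi_t$ of the mapping class group
irreducible? When are $\pi_s$ and $\pi_t$ equivalent?
\end{question}

\subsection{Results}\label{subsec:results}
We answer both questions. Let $S$ be a connected oriented surface of genus $g$
with $n$ punctures. Except in \S\ref{subsec:exceptional}, we assume that
$$
\xi=3g-3+n\ge 2,
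$$
and $\Gamma$ denotes a subgroup of finite index of the mapping class group
$\mcg(S)$. We exclude the zero foliation from $\mf$, and we write $I(F,G)$ for
the geometric intersection number.

The Thurston measure is homogeneous of degree $2\xi$. Hence the operators
$$
\pi(\gamma)\varphi=\varphi\circ\gamma^{-1}\quad(\gamma\in\mcg(S)),
\qquad
(D_s\varphi)(F)=e^{\xi s}\varphi(e^sF)\quad(s\in\R)
$$
are unitary on $L^2(\mf)=L^2(\mf,\mu)$. Let $\D\cong L^\infty(\R)$ be the
von Neumann algebra generated by the dilations $D_s$.

\subsubsection{The commutant}
The answer to Question \ref{q:1} is as follows.

\begin{theorem}[Commutant]\label{thm:commutant}
A bounded operator on $L^2(\mf)$ commutes with $\pi(\Gamma)$ if and only if it
belongs to $\D$.
\end{theorem}

A Fourier transform $T$ would satisfy $TD_s=D_{-s}T$ for all $s$.
By Theorem \ref{thm:commutant}, no non-zero bounded equivariant operator has
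this property.

\subsubsection{The principal series}
For $t\in\R$, let $H_t$ be the Hilbert space of measurable functions $f$ on
$\mf$ which satisfy
$$
f(rF)=r^{-\xi-it}f(F)\qquad(r>0)
$$
and are square integrable over $\pmf$ (cf.\ \S\ref{subsec:measure}).
The formula $\pi_t(\gamma)f=f\circ\gamma^{-1}$ defines a unitary
representation on $H_t$. The \emph{Mellin transform}
\begin{equation}\label{eq:mellin}
\hat\varphi_t(F)=\int_0^\infty r^{\xi+it}\varphi(rF)\,\frac{dr}{r}
\end{equation}
gives an equivariant isomorphism
\begin{equation}\label{eq:plancherel}
L^2(\mf)\cong\int_\R^{\oplus}H_t\,\frac{dt}{2\pi},
\end{equation}
under which $\D$ is the algebra of multiplications by bounded functions of $t$.

\begin{theorem}[Principal series]\label{thm:principal}
For every $t\in\R$, the restriction of $\pi_t$ to $\Gamma$ is irreducible.
The restrictions of $\pi_s$ and $\pi_t$ are equivalent only when $s=t$.
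\end{theorem}

Thus the symmetry $t\mapsto-t$ of the classical principal series is absent.
We point out that Theorem \ref{thm:commutant} is not a formal consequence of
Theorem \ref{thm:principal}. For a discrete group, a direct integral of
pairwise inequivalent irreducible representations can have a non-commutative
commutant, and this happens for the torus (cf.\ \S\ref{subsec:exceptional}).

\begin{corollary}[Invariant subspaces and translates]\label{cor:wiener}
The following hold.
\begin{itemize}
\item[{\rm (1)}]
The closed $\Gamma$-invariant subspaces of $L^2(\mf)$ are exactly the spaces
$\int_J^\oplus H_t\,dt$, where $J\subset\R$ is a Borel set.
\item[{\rm (2)}]
The $\Gamma$-translates of $\varphi\in L^2(\mf)$ span a dense subspace if and
only if $\hat\varphi_t\ne0$ for almost every $t$.
\item[{\rm (3)}]
Let $\ell$ be the length function of a complete hyperbolic metric of finite
area on $S$. A function in $L^2(\mf)$ whose integral over
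$\{\ell\circ\gamma\le1\}$ vanishes for every $\gamma\in\Gamma$ is zero.
\end{itemize}
\end{corollary}

\subsubsection{Rigidity of the boundary realization}
A \emph{boundary module} is a unitary representation $\rho$ of $\Gamma$ on a
Hilbert space $\HH$, together with a projection-valued Borel measure $P$ on
$\pmf$, such that $P(\pmf)={\rm id}$ and
$$
\rho(\gamma)P(E)\rho(\gamma)^{-1}=P(\gamma E).
$$
We do not assume any relation between $P$ and the Thurston measure.
The spaces $L^2(\mf)$ and $H_t$ are boundary modules, where $P(E)$ is
multiplication by the indicator function $\one_E$ of the cone over $E$.
Theorems \ref{thm:commutant} and \ref{thm:principal} are deduced from the
following.

\begin{theorem}[Boundary rigidity]\label{thm:rigidity}
Let $\HH$ be a boundary module, and let $T$ be a bounded $\Gamma$-equivariant
operator from $L^2(\mf)$, or from some $H_t$, to $\HH$. Then
$$
T(\one_E\,\varphi)=P(E)\,T\varphi
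$$
for all $\varphi$ and all Borel sets $E\subset\pmf$.
\end{theorem}

Uniqueness of the boundary realization is called \emph{monotony} by G.~Kuhn
and T.~Steger, who proved it for certain representations of free groups
\cite{KS}. A.~Boyer and Garncarek \cite{BG} proved it for a wider class of
boundary representations.

\begin{corollary}[Disjointness]\label{cor:disjoint}
Let $\HH$ be a boundary module such that $P$ is concentrated on a null set for
the Thurston measure class. Then there is no non-zero bounded equivariant
operator from $L^2(\mf)$ or from $H_t$ to $\HH$. In particular, these
representations are disjoint from the regular representation of $\Gamma$.
\end{corollary}

Corollary \ref{cor:disjoint} applies to the quasi-regular representation of any
singular quasi-invariant measure on $\pmf$. By a theorem of V.~Gadre
\cite{Gad}, harmonic measures of finitely supported generating random walks on
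$\mcg(S)$ are examples.

\medskip
The proofs of irreducibility in \cite{BM}, \cite{Gar} and \cite{Ma2} study
averages of the positivity preserving operators $\pi_0(\gamma)$.
Our proof starts from the intertwiner. Suppose that $T$ moves mass from one
part of $\pmf$ to another. By averaging along the Teichm\"uller flow, we
construct from $T$ a non-zero kernel of the form $k(I(F,G))$ which satisfies an
$L^2$-estimate. We then show that no such kernel exists. Near a pants
decomposition, the intersection number is asymptotic to a sum of the absolute
values of $\xi$ determinants. Once there are two determinants, the estimate
fails by a logarithmic factor.

\subsection{Plan of this paper}
In \S\ref{sec:prelim} we state the known facts which we use.
In \S\ref{sec:flow} we study averages along the Teichm\"uller flow.
In \S\ref{sec:kernels} we prove that a function of the intersection number
cannot be a bounded kernel. These two ingredients are combined in
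\S\ref{sec:rigidity} to prove Theorem \ref{thm:rigidity}.
The remaining statements are deduced in \S\ref{sec:decomposition}, where we
also see that the hypothesis $\xi\ge2$ is necessary.

\section{Measured foliations}\label{sec:prelim}

\subsection{Intersection number and extremal length}
The intersection number is a continuous, symmetric, $\mcg(S)$-invariant
function on $\mf\times\mf$. It is homogeneous of degree one in each variable,
and $I(F,F)=0$ (cf.\ \cite{FLP}, \cite{Rees}).

Fix a point $x_0$ of Teichm\"uller space and put $|F|=\ext_{x_0}(F)^{1/2}$.
This function is positive, continuous and homogeneous of degree one
\cite{Ker80}, and it satisfies Minsky's inequality \cite{Min}
\begin{equation}\label{eq:minsky}
I(F,G)\le|F|\,|G|.
\end{equation}
We identify $\pmf$ with the compact set $\{|F|=1\}$ and write $[F]=F/|F|$.
A function on $\pmf$ is also regarded as a function on $\mf$ which is constant
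on rays.

We call $F$ \emph{uniquely ergodic} if every $G$ with $I(F,G)=0$ is a multiple
of $F$. On $\pmf$, the function $-\frac12\log I$ is the boundary value of the
Gromov product of the Teichm\"uller distance \cite[Corollary 1]{Miy}.
As in \cite[\S9]{Miy}, we use the vanishing of $I$ to recognize uniquely
ergodic points, in the following form.

\begin{lemma}[Oscillation]\label{lem:oscillation}
For $\theta\in C(\pmf)$, $\delta>0$ and $u\in\pmf$, set
$$
\omega_\delta(u)=\max\{|\theta(u)-\theta(u')|\mid u'\in\pmf,\ I(u,u')\le\delta\}.
$$
Then $\omega_\delta$ is upper semicontinuous. If $u$ is uniquely ergodic, then
$\omega_\delta(u)\to0$ as $\delta\to0$.
\end{lemma}

\begin{proof}
The set $\{(u,u')\mid I(u,u')\le\delta\}$ is compact, which gives the first
assertion. If $u$ is uniquely ergodic, the compact sets
$\{u'\mid I(u,u')\le\delta\}$ decrease to $\{u\}$.
\end{proof}

\subsection{The Thurston measure}\label{subsec:measure}
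Fix a pants decomposition $\alpha_1,\dots,\alpha_\xi$ of $S$.
The \emph{Dehn--Thurston coordinates} $(m_j,t_j)_{j=1}^\xi$, where
$m_j=I(\,\cdot\,,\alpha_j)$, give a homogeneous homeomorphism from $\mf$ to
$(\R^2/\pm1)^\xi-\{0\}$. The Dehn twist $d_j$ along $\alpha_j$, in a suitable
direction, replaces $t_j$ by $t_j+m_j$ and fixes the other coordinates.
The Thurston measure $\mu$ is $\mcg(S)$-invariant, and we normalize it to be
the Lebesgue measure in these coordinates (cf.\ \cite{PH}, \cite{LM}).
Almost every measured foliation is uniquely ergodic
(\cite{Mas82}, \cite{Vee82}; see also \cite{Ker85}).

There is a finite non-atomic measure $\nu$ on $\pmf$ such that
$$
\int_{\mf}\varphi\,d\mu
=\int_{\pmf}\int_0^\infty\varphi(ru)\,r^{2\xi}\,\frac{dr}{r}\,d\nu(u).
$$
The invariance of $\mu$ gives $(d\gamma_*\nu/d\nu)(u)=|\gamma^{-1}u|^{-2\xi}$.
We identify $H_t$ with $L^2(\pmf,\nu)$ by restriction. The last formula shows
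that $\pi_t$ is unitary.

For $\varphi\in L^2(\mf)$ and $F\in\mf$, put
\begin{equation}\label{eq:J}
(J_F\varphi)(x)=e^{\xi x}\varphi(e^xF)\qquad(x\in\R).
\end{equation}
The map $\varphi\mapsto(J_u\varphi)_{u\in\pmf}$ identifies $L^2(\mf)$ with
$L^2(\pmf,\nu;L^2(\R))$, and it turns dilations into translations of $\R$.
Since $\hat\varphi_t(u)=\int e^{itx}J_u\varphi(x)\,dx$, the isomorphism
\eqref{eq:plancherel} is Plancherel's theorem on $\R$.

\subsection{Transverse pairs}\label{subsec:transverse}
A pair $(F,G)$ is \emph{transverse} if $I(F,H)+I(G,H)>0$ for all $H\in\mf$.
The transverse pairs form an open set $\Q\subset\mf\times\mf$, on which $I>0$.
If $I(F,G)>0$ and one of $F$ and $G$ is uniquely ergodic, then $(F,G)\in\Q$.
In particular, $\Q$ has full measure for $\mu^2=\mu\times\mu$.

Taking the horizontal and vertical foliations identifies the bundle of non-zero
integrable holomorphic quadratic differentials over Teichm\"uller space with
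$\Q$. This identification is an equivariant homeomorphism, and it takes the
area to $I$ (\cite{GM}, \cite{HM}). Hence $\mcg(S)$ acts properly
discontinuously on $\Q$. For a compact set $\K\subset\Q$, let $N(\K)$ be the
finite number of mapping classes $\gamma$ with $\gamma\K\cap\K\ne\emptyset$.
Then
\begin{equation}\label{eq:multiplicity}
\#\{\gamma\in\mcg(S)\mid\gamma p\in\K\}\le N(\K)
\qquad(p\in\mf\times\mf).
\end{equation}

The \emph{Teichm\"uller flow} is given by
$$
a_s(F,G)=(e^{-s}F,e^sG).
$$
It commutes with $\mcg(S)$ and preserves $I$ and $\mu^2$. The measure $\mu^2$
is a multiple of the Masur--Veech measure (cf.\ \cite{Mir}), and the quotient
of $\Q\cap\{I\le1\}$ by $\mcg(S)$ has finite measure
(\cite{Mas82}, \cite{Vee86}, \cite{MS}).

It suffices to prove our three theorems for a subgroup of finite index in
$\Gamma$. \emph{In their proofs, we therefore assume that $\Gamma$ is torsion
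free and normal in $\mcg(S)$.} Then $\Gamma$ acts freely on $\Q$.
By a \emph{band} we mean a set $\Q\cap\{r_1\le I\le r_2\}$ with
$0<r_1<r_2<\infty$. The quotient of a band by $\Gamma$ has finite measure.

\section{Averages along the Teichm\"uller flow}\label{sec:flow}

For a function $\Phi$ on $\Q$, we write
$\Phi^\Gamma=\sum_{\gamma\in\Gamma}\Phi\circ\gamma$.
If $\Phi$ is integrable on a band, then $\Phi^\Gamma$ is integrable on the
quotient of the band, with the same integral.

\subsection{Contraction}
The next lemma allows us to replace a variable foliation $F$ by a fixed
foliation $F_0$.

\begin{lemma}[Contraction]\label{lem:contraction}
Let $\theta\in C(\pmf)$, and let $W\subset\mf$ be a compact set with
$\supp\theta\times W\subset\Q$. Let $\Omega$ be a locally integrable function
on $\mf\times\mf$ which vanishes outside $\mf\times W$.
Let $A,B\subset\mf$ be compact sets with $A\times B\subset\Q$, and suppose that
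$F_0\in\mf$ satisfies $I(F_0,\,\cdot\,)>0$ on $B$. Then
$$
\lim_{s\to+\infty}\int_{A\times B}\sum_{\gamma\in\Gamma}
|\theta(\gamma F)-\theta(\gamma F_0)|\;|\Omega(\gamma a_s(F,G))|\,d\mu^2=0.
$$
\end{lemma}

\begin{proof}
Choose $0<r_1<r_2$ such that $r_1\le I\le r_2$ on $(A\cup\{F_0\})\times B$,
and let $M$ be the maximum of $|\cdot|$ on $W$.
If the term of $\gamma$ does not vanish at $(F,G)$, then $e^s\gamma G\in W$.
By \eqref{eq:minsky},
$$
r_1\le I(F,G)=I(e^{-s}\gamma F,e^s\gamma G)\le Me^{-s}|\gamma F|,
$$
and the same holds with $F_0$ in place of $F$. Therefore
$$
I([\gamma F],[\gamma F_0])=\frac{I(F,F_0)}{|\gamma F|\,|\gamma F_0|}
\le\delta(s):=Ce^{-2s},
$$
where $C>0$ does not depend on $s$, $\gamma$, $F$ or $G$. It follows that
$|\theta(\gamma F)-\theta(\gamma F_0)|\le\omega_{\delta(s)}(\gamma F)$.

The sets $\gamma a_s(A\times B)$ lie in the band $\{r_1\le I\le r_2\}$, and
they cover each point at most $N(A\times B)$ times. Since $\gamma a_s$
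preserves $\mu^2$, the integral in the statement is at most
\begin{equation}\label{eq:unfold}
N(A\times B)\int_{\{r_1\le I\le r_2\}}
\omega_{\delta(s)}(F)\,|\Omega(F,G)|\,d\mu^2 .
\end{equation}

By compactness, there is $c>0$ such that $I(u,u')+I(u,G)\ge2c$ for all
$u\in\pmf$, $u'\in\supp\theta$ and $G\in W$.
Suppose that $\delta\le c$ and $\omega_\delta(u)\ne0$. Then $I(u,u')\le c$ for
some $u'\in\supp\theta$, where possibly $u'=u$. Hence $I(u,\,\cdot\,)\ge c$
on $W$. Thus, for large $s$, the integrand in \eqref{eq:unfold} vanishes
outside the compact set $\{r_1/M\le|F|\le r_2/c\}\times W$.
It is bounded by $2\|\theta\|_\infty|\Omega|$, and it tends to zero almost
everywhere by Lemma \ref{lem:oscillation}. The dominated convergence theorem
completes the proof.
\end{proof}

\subsection{Ergodicity}
For $\Gamma=\mcg(S)$, the first part of the next proposition is the ergodicity
of the Teichm\"uller flow (\cite{Mas82}, \cite{Vee86}), and the second is
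Masur's theorem \cite{Mas85} (see also \cite{LM}). We need both for subgroups
of finite index. We give Hopf's argument for the first part, and we reduce the
second to Masur's theorem.

\begin{proposition}[Ergodicity]\label{prop:ergodic}
The following hold.
\begin{itemize}
\item[{\rm (1)}]
A measurable function on $\Q$ which is invariant under $\Gamma$ and the flow
agrees almost everywhere with a function of $I$.
\item[{\rm (2)}]
The group $\Gamma$ acts ergodically on $(\mf,\mu)$.
\end{itemize}
\end{proposition}

\begin{proof}
(1)\quad
It suffices to treat bounded functions on the quotient $Y$ of a band
$\{r_1\le I\le r_2\}$. Let $\mathbb{E}$ be the conditional expectation from
$L^1(Y)$ onto the flow-invariant functions. Consider
$$
\Phi(F,G)=\theta(F)\,\eta(G)\,\chi(I(F,G)),
$$
where $\theta\in C(\pmf)$, $\eta\in C_c(\mf)$,
$\supp\theta\times\supp\eta\subset\Q$, and $\chi$ is continuous on $[r_1,r_2]$
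and zero elsewhere. Since $([F],G,I)$ are coordinates on $\Q$, the functions
$\Phi^\Gamma$ span a dense subspace of $L^1(Y)$.

Fix a uniquely ergodic $F_0$. By Lemma \ref{lem:contraction},
$$
\Phi^\Gamma(a_s(F,G))-\chi(I(F,G))\sum_{\gamma\in\Gamma}
\theta(\gamma F_0)\,\eta(e^s\gamma G)\longrightarrow0
$$
in $L^1(A\times B)$, whenever $A\times B\subset\Q$ is compact and $B$ misses
the ray of $F_0$. Countably many such sets cover almost all of $\Q$.
By the mean ergodic theorem, $\mathbb{E}\Phi^\Gamma$ is therefore an almost
everywhere limit of functions of $(G,I)$. By density, every invariant function
in $L^1(Y)$ is a function of $(G,I)$. Being flow-invariant, it is a function
of $([G],I)$.

The exchange of $F$ and $G$ preserves $\mu^2$ and $I$, commutes with $\Gamma$,
and reverses the flow. Hence an invariant function is also a function of
$([F],I)$. In the coordinates $([F],[G],I,|G|)$, the measure $\mu^2$ is
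equivalent to a product measure. By Fubini's theorem, the function depends
only on $I$.

\medskip
(2)\quad
Let $f\in L^\infty(\mf)$ be $\Gamma$-invariant. The coefficients of the
polynomial $\prod_{\gamma\in\mcg(S)/\Gamma}(X-f\circ\gamma)$ are
$\mcg(S)$-invariant, and so they are constant by Masur's theorem.
Thus $f$ takes at most $[\mcg(S):\Gamma]$ essential values, and $\Gamma$ has
finitely many ergodic components. The group $\R_{>0}$ permutes them. Since it
is divisible, it fixes each of them. Hence $(F,G)\mapsto f(F)$ is
flow-invariant, and (1) gives $f(F)=k(I(F,G))$ almost everywhere for some $k$.
Rescaling $G$ shows that $k$ is essentially constant.
\end{proof}

\subsection{The mean of a function}
By homogeneity, the measure on $\Gamma\backslash\Q$ is sent by $I$ to
$c_\Gamma r^{2\xi-1}dr$ for some $0<c_\Gamma<\infty$.
Let $\Phi$ be integrable on every band. We define its \emph{mean}
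$k_\Phi\in L^1_{\rm loc}(0,\infty)$ by requiring that $k_\Phi\circ I$ be the
conditional expectation of $\Phi^\Gamma$ given $I$. Equivalently,
\begin{equation}\label{eq:mean}
\int_{\Q}\Phi\cdot(\chi\circ I)\,d\mu^2
=c_\Gamma\int_0^\infty k_\Phi(r)\chi(r)\,r^{2\xi-1}dr
\end{equation}
for all $\chi\in C_c(0,\infty)$. The mean ergodic theorem and
Proposition \ref{prop:ergodic} give
\begin{equation}\label{eq:average}
\frac1L\int_0^L\Phi^\Gamma\circ a_s\,ds\longrightarrow k_\Phi\circ I
\qquad(L\to\infty)
\end{equation}
in $L^1$ of the quotient of every band. By \eqref{eq:multiplicity}, the
convergence also holds in $L^1(\K)$ for every compact $\K\subset\Q$.

\section{Kernels defined by the intersection number}\label{sec:kernels}

A set $A\subset\mf$ is \emph{narrow} if $F\in A$ and $rF\in A$ imply $r\le2$.
A pair $(A,B)$ of compact subsets of $\mf$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $I>0$ on $A\times B$;
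\item[(A2)] $A$ is narrow;
\item[(A3)] there is $F_0\in\mf$ with $1\le I(F_0,\,\cdot\,)\le2$ on $B$.
\end{itemize}
For $k\in L^1_{\rm loc}(0,\infty)$, integration along rays and (A1) show that
$k\circ I$ is integrable on $A\times B$. We say that $k$ is a \emph{bounded
kernel} if there is a constant $C$ such that
\begin{equation}\label{eq:bounded}
\left|\int k(I(F,G))\,\varphi(F)\,\psi(G)\,d\mu^2\right|
\le C\,\|\varphi\|_2\,\|\psi\|_2
\end{equation}
for all admissible pairs $(A,B)$ and all bounded measurable functions
$\varphi$ and $\psi$ vanishing outside $A$ and $B$, respectively.
Our aim in this section is the following. It is the only place where we need
$\xi\ge2$.

\begin{proposition}[Vanishing]\label{prop:vanishing}
Every bounded kernel is zero almost everywhere.
\end{proposition}

\subsection{Regularization}

\begin{lemma}[Continuity and decay]\label{lem:regular}
If there is a non-zero bounded kernel, then there is a non-zero continuous
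bounded kernel $k$ such that $r^\xi k(r)$ is bounded on $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $k_0\ne0$ be a bounded kernel with constant $C$. If $(A,B)$ is admissible,
so is $(rA,B)$. By a change of variables, $y\mapsto k_0(ry)$ is a bounded
kernel with constant $Cr^{-\xi}$.

Choose $F_1$ and $G_1$ with $I(F_1,G_1)=1$. Small compact neighborhoods $A_1$
of $F_1$ and $B_1$ of $G_1$ form an admissible pair, with $F_0=\frac32F_1$.
Take non-negative continuous functions $\varphi_1$ and $\psi_1$ of integral
one, supported in $A_1$ and $B_1$, and set
$$
k(r)=\int k_0(rI(F,G))\,\varphi_1(F)\psi_1(G)\,d\mu^2
=\int_0^\infty k_0(ry)\,w(y)\,dy .
$$
Here $w(y)\,dy$ is the image of $\varphi_1\psi_1\,d\mu^2$ under $I$.
Integration along rays shows that $w$ is a bounded probability density, and its
support is close to $1$. The first expression gives
$|k(r)|\le C\|\varphi_1\|_2\|\psi_1\|_2\,r^{-\xi}$.
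The second shows that $k$ is continuous and is a bounded kernel. It also shows
that $k\to k_0$ in $L^1_{\rm loc}$ as $A_1$ and $B_1$ shrink. Hence $k\ne0$
when they are small enough.
\end{proof}

\subsection{The intersection number near a pants decomposition}
Let $\Pi=(0,\infty)\times\R$. For $x=(m_j,t_j)_j\in\Pi^\xi$, we denote by
$F(x)$ the foliation with Dehn--Thurston coordinates $x$.
For $x'=(m'_j,t'_j)_j\in\Pi^\xi$, put
$$
\Delta(x,x')=\sum_{j=1}^\xi|m_jt'_j-m'_jt_j| .
$$

\begin{lemma}[Twisting estimate]\label{lem:twist}
There is a constant $C$ such that
$$
|I(F(x),F(x'))-\Delta(x,x')|\le C\Big(\sum_jm_j\Big)\Big(\sum_jm'_j\Big)
$$
for all $x,x'\in\Pi^\xi$.
\end{lemma}

\begin{proof}
For a multitwist $d=d_1^{n_1}\cdots d_\xi^{n_\xi}$, Ivanov's inequality
\cite[Lemma 4.2]{Iv} gives
\begin{equation}\label{eq:ivanov}
\Big|I(dF,G)-\sum_j|n_j|\,I(F,\alpha_j)I(G,\alpha_j)\Big|
\le I(F,G)+2\sum_jI(F,\alpha_j)I(G,\alpha_j).
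\end{equation}
It passes from simple closed curves to all $F,G\in\mf$ by homogeneity and
continuity.

Let $p_j$ and $p'_j$ be the integer parts of $t_j/m_j$ and $t'_j/m'_j$. Write
$$
F(x)=d_1^{p_1}\cdots d_\xi^{p_\xi}F,\qquad
F(x')=d_1^{p'_1}\cdots d_\xi^{p'_\xi}G .
$$
The twist coordinates of $F$ and $G$ lie in $[0,m_j]$ and $[0,m'_j]$.
By compactness and homogeneity, $I(F,G)\le C'(\sum m_j)(\sum m'_j)$ for a
constant $C'$. We apply \eqref{eq:ivanov} with $n_j=p_j-p'_j$.
Then $I(dF,G)=I(F(x),F(x'))$, and $|n_j|m_jm'_j$ differs from
$|m_jt'_j-m'_jt_j|$ by at most $m_jm'_j$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:vanishing}}
By Lemma \ref{lem:regular}, it suffices to show that a continuous bounded
kernel $k$ with $r^\xi k(r)$ bounded is zero. Let $C$ be its constant in
\eqref{eq:bounded}.

\begin{claim}\label{claim:model}
Let $A,B\subset\Pi^\xi\cap\{1\le m_\xi\le2\}$ be compact sets with $\Delta>0$
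on $A\times B$. If $\varphi$ and $\psi$ are bounded measurable functions
vanishing outside $A$ and $B$, then
\begin{equation}\label{eq:model}
\left|\iint k(\Delta(x,x'))\,\varphi(x)\psi(x')\,dx\,dx'\right|
\le C\,\|\varphi\|_2\,\|\psi\|_2 .
\end{equation}
\end{claim}

\begin{proof}
For $\epsilon>0$, define
$\Lambda_\epsilon(x)=F((\epsilon m_j,\epsilon^{-1}t_j)_j)$.
This is a measure preserving embedding of $\Pi^\xi$ in $\mf$.
By Lemma \ref{lem:twist},
$$
I(\Lambda_\epsilon(x),\Lambda_\epsilon(x'))=\Delta(x,x')+O(\epsilon^2)
$$
uniformly on $A\times B$. Moreover
$I(\epsilon^{-1}\alpha_\xi,\Lambda_\epsilon(x))=m_\xi\in[1,2]$ on $A\cup B$.
Hence $(\Lambda_\epsilon A,\Lambda_\epsilon B)$ is admissible for small
$\epsilon$. Apply \eqref{eq:bounded} to $\varphi\circ\Lambda_\epsilon^{-1}$ and
$\psi\circ\Lambda_\epsilon^{-1}$, and let $\epsilon\to0$.
\end{proof}

Write a point of $\Pi^\xi$ as $(m,t,z)$, with $(m,t)\in\Pi$ and
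$z\in\Pi^{\xi-1}$. Then
$$
\Delta=|mt'-m't|+\Delta'(z,z'),
$$
where $\Delta'$ is the sum of the terms with $j\ge2$.
Fix $r_0>0$. Since $\xi\ge2$, there are $z_0,z'_0\in\Pi^{\xi-1}$, both with
$m_\xi=3/2$, such that $\Delta'(z_0,z'_0)=r_0$. Let $Z$ and $Z'$ be closed
balls about these points, so small that $1\le m_\xi\le2$ on both and
$\Delta'\ge r_0/2$ on $Z\times Z'$. Set
$$
\kappa(y)=\int_Z\int_{Z'}k(y+\Delta'(z,z'))\,dz'\,dz\qquad(y\ge0).
$$
This function is integrable on $[0,\infty)$, because $k(r)=O(r^{-\xi})$ and
$\xi\ge2$.

For $R>1$, let $h_R(m,t)=1/m$ if $R\le m\le R^2$ and $0\le t\le m$, and let
$h_R=0$ otherwise. Then $\|h_R\|_2^2=\log R$.
We apply Claim \ref{claim:model} to
$$
\varphi=h_R\otimes\one_Z,\qquad\psi=h_R\otimes\one_{Z'} .
$$
The right-hand side of \eqref{eq:model} is $O(\log R)$ as $R\to\infty$.
After the substitutions $t=mp$ and $t'=m'p'$, the integral on the left-hand
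side becomes
\begin{align*}
&\int_R^{R^2}\!\!\int_R^{R^2}\!\!\int_0^1\!\!\int_0^1
\kappa(mm'|p-p'|)\,dp\,dp'\,dm\,dm'\\
&\qquad=\int_R^{R^2}\!\!\int_R^{R^2}
\left(2\int_0^{mm'}\Big(1-\frac{y}{mm'}\Big)\kappa(y)\,dy\right)
\frac{dm\,dm'}{mm'}\\
&\qquad=(\log R)^2\left(2\int_0^\infty\kappa(y)\,dy+o(1)\right).
\end{align*}
Therefore $\int_0^\infty\kappa(y)\,dy=0$. In other words, the continuous
function $\tilde k(r)=\int_r^\infty k(y)\,dy$ satisfies
$$
\int_Z\int_{Z'}\tilde k(\Delta'(z,z'))\,dz'\,dz=0 .
$$
Shrinking $Z$ and $Z'$, we obtain $\tilde k(r_0)=0$. Since $r_0$ is arbitrary,
$k=0$. \qed

\section{Rigidity of the boundary realization}\label{sec:rigidity}

In order to treat $L^2(\mf)$ and the spaces $H_t$ together, we prove a slightly
stronger statement than Theorem \ref{thm:rigidity}. Let $L^2_c(\mf)$ be the
space of square integrable functions which vanish outside a compact subset
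of $\mf$.

\begin{theorem}[Locality]\label{thm:local}
Let $\HH$ be a boundary module, and let $T\colon L^2_c(\mf)\to\HH$ be a
$\Gamma$-equivariant linear map. Suppose that there is a constant $C_T$ such
that $\|T\varphi\|\le C_T\|\varphi\|_2$ whenever $\varphi$ vanishes outside a
narrow set. Then $T(\one_E\varphi)=P(E)T\varphi$ for all
$\varphi\in L^2_c(\mf)$ and all Borel sets $E\subset\pmf$.
\end{theorem}

Theorem \ref{thm:rigidity} for $L^2(\mf)$ follows by density.
For an intertwiner $T\colon H_t\to\HH$, we apply Theorem \ref{thm:local} to
$\varphi\mapsto T\hat\varphi_t$. The hypothesis holds because the
Cauchy--Schwarz inequality in \eqref{eq:mellin} gives
$\|\hat\varphi_t\|^2\le(\log2)\|\varphi\|_2^2$ when $\varphi$ vanishes outside
a narrow set. The map $\varphi\mapsto\hat\varphi_t$ commutes with $\one_E$.
It is onto $H_t$, since $f=\hat\varphi_t$ for
$\varphi=f\cdot\one_{\{1\le|F|\le e\}}$. This gives
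Theorem \ref{thm:rigidity} for $H_t$.

\subsection{Coefficients of the intertwiner}
Let $T$ be as in Theorem \ref{thm:local} and let $v\in\HH$.
We take inner products to be linear in the first variable.
A compact set is a finite union of narrow Borel sets. Hence there is
$f_v\in L^2_{\rm loc}(\mf)$ such that
$$
\langle T\varphi,v\rangle=\int\varphi f_v\,d\mu\qquad(\varphi\in L^2_c(\mf)).
$$
By equivariance and a change of variables,
\begin{equation}\label{eq:coefficient}
\langle TD_s\varphi,\rho(\gamma^{-1})v\rangle
=e^{-\xi s}\int\varphi(F)\,f_v(e^{-s}\gamma F)\,d\mu(F).
\end{equation}
Notice that we do not assume that $T$ is compatible with dilations.

\subsection{Construction of a bounded kernel}

\begin{proposition}[The mean is a bounded kernel]\label{prop:kernel}
Let $U,V\subset\pmf$ be compact sets with $U\times V\subset\Q$, and suppose
that $P(V)v=v$. Let $\theta\in C(\pmf)$ be supported in $U$, and let
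$\eta\in C_c(\mf)$ be supported in the cone over $V$. Then
$$
\Phi(F,G)=\theta(F)\,f_v(F)\,\eta(G)
$$
is integrable on every band, and its mean $k_\Phi$ is a bounded kernel.
\end{proposition}

\begin{proof}
Put $W=\supp\eta$. Since $I$ is positive on the compact set $U\times W$, the
restriction of $\Phi$ to a band has compact support. So it is integrable.
For the same reason, the sets
\begin{align*}
U^*&=\{F\mid[F]\in U,\ 1\le I(F,G)\le2\ \text{for some }G\in W\},\\
\K&=\{(F,G)\mid F\in U^*,\ [G]\in V,\ 1\le I(F,G)\le2\}\subset\Q
\end{align*}
are compact. Let $N=N(\K)$. This number depends only on $U$, $V$ and $W$.

Let $(A,B)$ be an admissible pair, with $F_0$ as in (A3), and let $\varphi$ and
$\psi$ be as in \eqref{eq:bounded}. We shall prove \eqref{eq:bounded} for
$k_\Phi$ with
$$
C=C_T\,N\,\|\theta\|_\infty\,\|\eta\|_2\,\|v\| .
$$
Up to a null set, $B$ is an increasing union of compact sets of uniquely
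ergodic foliations. By dominated convergence, we may assume that $B$ itself
consists of such foliations. Then $A\times B$ and $\{F_0\}\times B$ are compact
subsets of $\Q$ (cf.\ \S\ref{subsec:transverse}).

For $s\ge0$, set
$$
\Gamma_s=\{\gamma\in\Gamma\mid[\gamma F_0]\in U,\ e^s\gamma B\cap W\ne\emptyset\}.
$$

\begin{claim}\label{claim:overlap}
The set $\Gamma_s$ is finite. Each point of $\pmf$ lies in $\gamma^{-1}V$ for
at most $N$ elements $\gamma\in\Gamma_s$.
\end{claim}

Indeed, let $\gamma\in\Gamma_s$, and take $G\in B$ with $e^s\gamma G\in W$.
We have $I(e^{-s}\gamma F_0,e^s\gamma G)=I(F_0,G)\in[1,2]$. Hence
$e^{-s}\gamma F_0\in U^*$ and $\gamma a_s(F_0,G)\in\K$.
Since $a_s(\{F_0\}\times B)$ is compact in $\Q$, proper discontinuity shows
that $\Gamma_s$ is finite. Suppose now that $u\in\gamma^{-1}V$.
Then $I(F_0,u)>0$, because $U\times V\subset\Q$. The point
$$
p=\left(e^{-s}F_0,\ \frac{e^su}{I(F_0,u)}\right)
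$$
does not depend on $\gamma$, and it satisfies $\gamma p\in\K$.
The claim follows from \eqref{eq:multiplicity}.

\medskip
Define
$$
c_\gamma=\theta(\gamma F_0)\,e^{\xi s}\int\psi(G)\,\eta(e^s\gamma G)\,d\mu(G),
\qquad
v_s=\sum_{\gamma\in\Gamma_s}\overline{c_\gamma}\,\rho(\gamma^{-1})v .
$$
We have $c_\gamma=0$ for $\gamma\notin\Gamma_s$.
The function $G\mapsto e^{\xi s}\eta(e^s\gamma G)$ has norm $\|\eta\|_2$ and is
supported in the cone over $\gamma^{-1}V$. By the Cauchy--Schwarz inequality
and Claim \ref{claim:overlap},
$$
\sum_{\gamma\in\Gamma_s}|c_\gamma|^2
\le\|\theta\|_\infty^2\|\eta\|_2^2
\sum_{\gamma\in\Gamma_s}\|\one_{\gamma^{-1}V}\psi\|_2^2
\le N\|\theta\|_\infty^2\|\eta\|_2^2\|\psi\|_2^2 .
$$
The vector $\rho(\gamma^{-1})v$ is fixed by $P(\gamma^{-1}V)$. Using
Claim \ref{claim:overlap} again, for any unit vector $w\in\HH$ we get
$$
|\langle v_s,w\rangle|
\le\|v\|\sum_{\gamma\in\Gamma_s}|c_\gamma|\,\|P(\gamma^{-1}V)w\|
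\le\sqrt N\,\|v\|\Big(\sum_{\gamma\in\Gamma_s}|c_\gamma|^2\Big)^{1/2}.
$$
The function $D_s\varphi$ vanishes outside the narrow set $e^{-s}A$.
Combining these estimates, we obtain
\begin{equation}\label{eq:uniform}
|\langle TD_s\varphi,v_s\rangle|\le C\,\|\varphi\|_2\,\|\psi\|_2
\qquad(s\ge0).
\end{equation}

On the other hand, \eqref{eq:coefficient} gives
$$
\langle TD_s\varphi,v_s\rangle=\int K_s(F,G)\,\varphi(F)\psi(G)\,d\mu^2,
$$
where
$$
K_s(F,G)=\sum_{\gamma\in\Gamma}
\theta(\gamma F_0)\,f_v(e^{-s}\gamma F)\,\eta(e^s\gamma G).
$$
If $\theta(\gamma F_0)$ is replaced by $\theta(\gamma F)$, this sum becomes
$\Phi^\Gamma(a_s(F,G))$. Lemma \ref{lem:contraction}, applied with
$\Omega(F,G)=f_v(F)\eta(G)$, shows that $K_s-\Phi^\Gamma\circ a_s\to0$ in
$L^1(A\times B)$. Since $\varphi$ and $\psi$ are bounded, \eqref{eq:uniform}
implies
$$
\limsup_{s\to+\infty}
\left|\int\Phi^\Gamma(a_s(F,G))\,\varphi(F)\psi(G)\,d\mu^2\right|
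\le C\,\|\varphi\|_2\,\|\psi\|_2 .
$$
Averaging over $s$ and using \eqref{eq:average}, we obtain \eqref{eq:bounded}
for $k_\Phi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
Let $V_0\subset\pmf$ be a non-empty compact set, and suppose that $P(V_0)v=v$.
We first show that $f_v$ vanishes almost everywhere outside the cone
over $V_0$.

Let $u\in\pmf-V_0$ be uniquely ergodic. Then $\{u\}\times V_0\subset\Q$.
Choose compact neighborhoods $U$ of $u$ and $V$ of $V_0$ with
$U\times V\subset\Q$. By Propositions \ref{prop:kernel} and
\ref{prop:vanishing} and by \eqref{eq:mean},
$$
\int\eta(G)\left(\int\theta(F)\,\chi(I(F,G))\,f_v(F)\,d\mu(F)\right)d\mu(G)=0
$$
for all $\chi\in C_c(0,\infty)$ and all $\theta$ and $\eta$ as in
Proposition \ref{prop:kernel}. The inner integral is a continuous function of
$G$ on the cone over $V$. Hence it vanishes at any interior point $G_1$ of this
cone. The map $F\mapsto([F],I(F,G_1))$ identifies the cone over $U$ with
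$U\times(0,\infty)$. As $\theta$ and $\chi$ are arbitrary, $f_v=0$ almost
everywhere over the interior of $U$. Countably many such interiors cover the
uniquely ergodic points of $\pmf-V_0$, and the assertion follows.

Now let $E\subset\pmf$ be a Borel set and $\varphi\in L^2_c(\mf)$.
By the above, $P(V_0)T(\one_{E^c}\varphi)=0$ for every compact $V_0\subset E$.
Finite Borel measures on $\pmf$ are inner regular, and so
$P(E)T(\one_{E^c}\varphi)=0$. The same holds with $E$ and $E^c$ exchanged.
Therefore
$$
T(\one_E\varphi)=P(E)T(\one_E\varphi)=P(E)T\varphi .
$$
This proves Theorem \ref{thm:local}, and with it Theorem \ref{thm:rigidity}.
\qed

\section{Decomposition of the representation}\label{sec:decomposition}

\subsection{Proof of Theorem \ref{thm:commutant}}
The algebra $\D$ commutes with $\pi(\Gamma)$. Conversely, let $T$ be a bounded
operator which commutes with $\pi(\Gamma)$. By Theorem \ref{thm:rigidity}, it
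commutes with $L^\infty(\pmf,\nu)$. Hence it is a decomposable operator on
$L^2(\pmf,\nu;L^2(\R))$ (cf.\ \cite[Chapter IV]{Tak}). That is, there is a
bounded measurable field $(T_u)_{u\in\pmf}$ of operators on $L^2(\R)$ such that
$J_uT\varphi=T_uJ_u\varphi$ almost everywhere for each $\varphi$, where $J_u$
is as in \eqref{eq:J}.

Let $(\tau_yh)(x)=h(x+y)$, and extend the field to $\mf$ by
$T_{e^yu}=\tau_yT_u\tau_y^{-1}$. Since $J_{e^yF}=e^{-\xi y}\tau_yJ_F$, we have
$J_FT\varphi=T_FJ_F\varphi$ for almost every $F$.
For $\gamma\in\Gamma$ we also have $J_{\gamma F}\pi(\gamma)=J_F$. Thus
$$
T_{\gamma F}J_F\varphi=J_{\gamma F}T\pi(\gamma)\varphi
=J_{\gamma F}\pi(\gamma)T\varphi=T_FJ_F\varphi
$$
almost everywhere. Let $(e_j)$ be an orthonormal basis of $L^2(\R)$, and define
$\varphi_j$ by $J_u\varphi_j=e_j$ for all $u\in\pmf$. For every $F$, the
vectors $J_F\varphi_j$ span a dense subspace. It follows that
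$T_{\gamma F}=T_F$ almost everywhere.

By (2) of Proposition \ref{prop:ergodic}, applied to the matrix coefficients,
$T_F$ is almost everywhere equal to a single operator $T_*$.
The relation $T_{e^yF}=\tau_yT_F\tau_y^{-1}$ shows that $T_*$ commutes with
translations, and then that $T_u=T_*$ for $\nu$-almost every $u$.
So $T_*$ is a Fourier multiplier, and $T\in\D$. \qed

\subsection{Proof of Theorem \ref{thm:principal}}
Let $T\colon H_s\to H_t$ be a bounded $\Gamma$-equivariant operator.
Identify both spaces with $L^2(\pmf,\nu)$. By Theorem \ref{thm:rigidity}, $T$
commutes with $L^\infty(\pmf,\nu)$, and so it is multiplication by a bounded
function $b$. Extend $b$ to $\mf$ by
$$
b(ru)=r^{i(s-t)}b(u)\qquad(r>0,\ u\in\pmf).
$$
Then $Tf=bf$ as functions on $\mf$, and the equivariance of $T$ says that $b$
is $\Gamma$-invariant. By Proposition \ref{prop:ergodic}, $b$ is constant.
If $s\ne t$, its homogeneity forces $b=0$. If $s=t$, then $T$ is a scalar, and
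$\pi_t$ is irreducible on $\Gamma$ by Schur's lemma. \qed

\subsection{Proofs of the corollaries}
Here $\Gamma$ is again any subgroup of finite index.

\begin{proof}[Proof of Corollary \ref{cor:wiener}]
A closed subspace is invariant if and only if its orthogonal projection
commutes with $\pi(\Gamma)$. The projections in $\D$ are the indicator
functions of Borel sets $J\subset\R$. Hence (1) follows from
Theorem \ref{thm:commutant}. The smallest such subspace containing $\varphi$
corresponds to $J=\{t\mid\hat\varphi_t\ne0\}$, which gives (2).
The indicator function $\varphi$ of $\{\ell\le1\}$ lies in $L^2(\mf)$ and
satisfies
$$
\hat\varphi_t=\frac{\ell^{-\xi-it}}{\xi+it}\ne0
$$
for all $t$. So (3) follows from (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disjoint}]
Suppose that $P(E)={\rm id}$ and $\nu(E)=0$. By Theorem \ref{thm:rigidity}, any
intertwiner satisfies $T\varphi=P(E)T\varphi=T(\one_E\varphi)=0$.
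For the last assertion, fix $u\in\pmf$ and let $P(E)$ act on $\ell^2(\Gamma)$
as multiplication by the indicator function of
$\{\gamma\mid[\gamma u]\in E\}$. This makes the left regular representation a
boundary module, and $P$ is concentrated on a countable set.
\end{proof}

\subsection{Comments on the exceptional cases}\label{subsec:exceptional}
Suppose that $\xi=1$, that is, $(g,n)=(1,1)$ or $(0,4)$.
Then $L^2(\mf)$ is the space of even functions in $L^2(\R^2)$, and the mapping
class group acts through ${\rm PSL}_2(\mathbb{Z})$. The representations $\pi_t$
are the restrictions of the spherical principal series of ${\rm PSL}_2(\R)$.
By \cite{CS}, they are irreducible, and they are pairwise inequivalent for
$t\ge0$. The symplectic Fourier transform commutes with ${\rm PSL}_2(\R)$,
conjugates $D_s$ to $D_{-s}$, and induces an equivalence between $\pi_t$ and
$\pi_{-t}$. Hence Theorems \ref{thm:commutant} and \ref{thm:rigidity} and the
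second assertion of Theorem \ref{thm:principal} all fail.

The difference goes beyond this one operator. On the spherical principal
series, the Plancherel measure of ${\rm PSL}_2(\R)$ is equivalent to the
Lebesgue measure. Therefore $\int_{t>0}^\oplus H_t\,dt$ embeds in
$L^2({\rm PSL}_2(\R))$, whose restriction to ${\rm PSL}_2(\mathbb{Z})$ is a
multiple of the regular representation. So this integral of pairwise
inequivalent irreducible representations is a factor representation of
type II, and so is $L^2(\mf)$. For $\xi\ge2$, in contrast, $L^2(\mf)$ is
multiplicity free by Theorem \ref{thm:commutant}, and it is disjoint from the
regular representation by Corollary \ref{cor:disjoint}.

\end{document}
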